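# The parabolic Calderón problem with time-dependent coefficients: uniqueness from one boundary patch

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a second-order parabolic operator with smooth real coefficients, all depending on space and time, is determined up to the natural gauge by its Dirichlet-to-Neumann map on an arbitrary boundary patch. The underlying compact manifold is determined as well. The result holds in every dimension, on any time interval, with no geometric or analyticity assumption. In particular, it solves the inverse problem for nonautonomous heat flows, previously known only for simple metrics and full boundary data.

## 1. Results

Let $I$ be a bounded open interval and $M$ a compact connected smooth manifold of dimension $n\ge1$. Consider
$$P=\partial_t-\Delta_{g(t)}+X+q,$$
where the metric $g$, the spatial vector field $X$ and the potential $q$ are real and smooth on $\bar I\times M$. Let $\Gamma\subset\partial M$ be nonempty and open. For $f\in C_c^\infty(I\times\Gamma)$, solve $Pu=0$ with boundary value $f$ and zero initial value, and set
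$$\Lambda f=\mu\,\partial_\nu u|_{I\times\Gamma}.$$
Here $\nu$ is the outward $g(t)$-unit normal. The smooth factor $\mu>0$, also unknown, accommodates the different definitions of flux.

A *gauge equivalence* between $P_1$ and $P_2$ consists of a diffeomorphism $\Phi(t,x)=(t,\Phi_t(x))$ and a smooth real function $\omega$ such that
$$P_1(e^{-\omega}u\circ\Phi)=e^{-\omega}(P_2u)\circ\Phi\qquad\text{for all }u.$$
It follows that $g_1(t)=\Phi_t^*g_2(t)$, and that $v\mapsto e^{\omega}v\circ\Phi$ intertwines the adjoints taken with respect to $dV_{g_j(t)}dt$.

**Theorem 1.** *Suppose that $\partial M_1$ and $\partial M_2$ share the patch $\Gamma$ and that $\Lambda_1=\Lambda_2$. Then $\mu_1=\mu_2$, and there is a gauge equivalence from $I\times M_1$ onto $I\times M_2$ with $\Phi=\mathrm{id}$ and $\omega=\partial_\nu\omega=0$ on $I\times\Gamma$.*

Such gauges preserve $\Lambda$, so the conclusion is optimal. We deduce Theorem 1 from an interior version, in which the boundaries may be empty. Let $u_j^f$ solve $P_ju=f$ with zero initial and Dirichlet data.

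**Theorem 2.** *Let $O$ be a common nonempty open subset of the interiors of $M_1$ and $M_2$. Suppose that on $I\times O$ we have $P_1=P_2$ and $u_1^f=u_2^f$ for all $f\in C_c^\infty(I\times O)$. Then there is a gauge equivalence from $I\times M_1$ onto $I\times M_2$ with $\Phi=\mathrm{id}$ and $\omega=0$ on $I\times O$.*

**Corollary 3.**

(a) *If $P_j=\partial_t-\Delta_{g_j(t)}$ and $\Lambda_1=\Lambda_2$, then $g_1(t)=\Psi^*g_2(t)$ for a single diffeomorphism $\Psi$ fixing $\Gamma$.*

(b) *Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a smooth bounded domain. For the equation $\rho\,\partial_tu=\operatorname{div}(\sigma\nabla u)$, the map $f\mapsto\sigma\partial_\nu u$ (Euclidean normal) on any patch $I\times\Gamma$ determines both smooth positive coefficients $\rho(t,x)$ and $\sigma(t,x)$.*

### Earlier work

For time-independent self-adjoint operators, uniqueness follows from spectral theory and the boundary control method [BK, Ta, CK, KKLM]. Time-independent non-self-adjoint operators were treated under a geometric control condition [KL].

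Time-dependent lower-order terms have been recovered when the principal part is known, beginning with Isakov [Is]. Recent results on manifolds assume a conformal product structure and injectivity of a ray transform, and also use initial and final states [LP, ZDJ].

For time-dependent *principal* coefficients, the best result we know is Feizmohammadi's [Fe]. He posed the full-data version of Corollary 3(b) and proved it when $(\rho/\sigma)\,dx^2$ is simple at every time. He also treated simple anisotropic media in dimension two, and left higher dimensions open.

Qiu, Fu, Ye and Zhou [QFYZ] extended his method to the Kelvin–Voigt equation $u_{tt}=\operatorname{div}(a\nabla u+b\nabla u_t)$, again with simplicity and full data. Corollary 3(b) removes both assumptions when $a=0$. We do not treat the memory term that appears when $a\ne0$.

### Method

Both [Fe] and [QFYZ] rely on boundary rigidity, which we do not use. Our scheme comes from the announced solution of the elliptic problem for $n\ge3$ in [OA]: use solutions as coordinates (see also [LLS]), transfer solutions by a mixed kernel, and shrink the radius of the transfer by a second-moment bootstrap. No result of [OA] is used, and time dependence rules out a reduction to it by the Laplace transform.

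There are three new ingredients: a mixed heat kernel obtained from observability (§2), a barrier that localizes this kernel (§4), and a Carleman estimate in Fock space (§5). Auxiliary notation is local to each section, except that throughout
$$T=t-s>0,\qquad \kappa=3/4.$$

## 2. The mixed heat kernel

Besides parabolic regularity, we use two classical facts.

**(UC)** A solution of a forward or backward parabolic equation with smooth coefficients on $J\times\Omega$, with $\Omega$ connected, that vanishes near $(t_0,x_0)$ vanishes near $\{t_0\}\times\Omega$ [SS].

**(G)** Write the Dirichlet heat kernel $H(t,x;s,y)$ in any local coordinates and gauge, as a density with respect to $dy$. Near an interior point where the principal coefficient matrix is the identity,
$$|\partial_x^\alpha H|\le C\,T^{-(n+|\alpha|)/2}e^{-\kappa|x-y|^2/4T},\qquad|\alpha|\le2 .$$
This is the parametrix bound of [Fr, Ch. 1]. Changing the operator away from the point changes $H$ near that point by $O(e^{-c/T})$.

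Assume the hypotheses of Theorem 2. Fix a ball $O'\Subset O$ and put $\mathcal F=C_c^\infty(I\times O')$. Let $v_j^f$ solve $P_j^*v=f$ with zero final and Dirichlet data. By duality, $v_1^f=v_2^f$ on $I\times O$. We have the following Runge property.

**(R)** Fix $s\in I$. No nonzero $L^2$ function or compactly supported interior distribution annihilates all $u_j^f(s)$ with $f\in\mathcal F$ supported before $s$. The same holds for $v_j^f(s)$ with $f$ supported after $s$.

Indeed, the adjoint solution with such a final value vanishes on $O'$ at all earlier times, hence everywhere by (UC). In particular, the spatial 1-jets of $u_j^f(s)$ at finitely many interior points can be prescribed.

**Lemma 4.** *A smooth Dirichlet solution of $P_ju=0$ on $[s,t]\times M_j$ satisfies*
$$\|u(t)\|_{L^2}\le e^{C/T}\sup_{[s,t]\times O'}(|u|+|\nabla u|).$$

*Proof.* We recall the argument of [FI] to show that a varying metric is harmless. Choose $\beta$ with $\beta=0$ and $\partial_\nu\beta<0$ on $\partial M_j$, and with $d\beta\ne0$ off $O'$. It is obtained by moving the critical points of a Morse function into $O'$. Put
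$$\theta(t')=\frac{AT}{(t'-s)(t-t')},\qquad \ell=\theta\,(e^{\lambda\beta}-2\max e^{\lambda\beta}),\qquad w=e^\ell u,$$
$$Sw=-\Delta w-|\nabla\ell|^2w-\ell_tw,\qquad S'w=w_t+2\nabla\ell\cdot\nabla w+2(\Delta\ell)w.$$
Then $Sw+S'w=O(|\nabla w|+\theta|w|)$. Integration by parts gives
$$\begin{aligned}(Sw,S'w)={}&\int 2\nabla^2\ell(\nabla w,\nabla w)+\Delta\ell\,|\nabla w|^2+\big(2\nabla^2\ell(\nabla\ell,\nabla\ell)-\Delta\ell\,|\nabla\ell|^2\big)w^2\\&-\int_{\partial}\partial_\nu\ell\,(\partial_\nu w)^2+O_\lambda\Big(\int|\nabla w|^2+A^{-1}\theta^3w^2\Big).\end{aligned}$$
The error includes all time derivatives of $g$, and the boundary term is nonnegative. For large $\lambda$, the first integrand dominates $\theta|\nabla w|^2+\theta^3w^2$ off $O'$. Taking $A$ large, the integral of this quantity over $M_j$ is bounded by a constant times its integral over $O'$. On the middle third of $[s,t]$ we have $e^\ell\ge e^{-C/T}$. The energy inequality finishes the proof. ∎

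**Proposition 5.** *There is a smooth kernel $K(t,x;s,y)$, defined for $x\in M_2$, $y\in M_1$ and $t>s$, such that*
$$P_2K=0\ \text{ in }(t,x),\qquad P_1^*K=0\ \text{ in }(s,y),\qquad |K|\le e^{C/T}.\tag{2.1}$$
*If $f\in\mathcal F$ is supported before $s$ and $f'\in\mathcal F$ after $t$, the associated operator satisfies*
$$K(t,s)u_1^f(s)=u_2^f(t),\qquad K(t,s)^*v_2^{f'}(t)=v_1^{f'}(s).\tag{2.2}$$

*Proof.* Apply Lemma 4 to $u_2^f$ on $[s+T/2,t]$. On $O'$ this function equals $u_1^f$, so parabolic smoothing gives $\|u_2^f(t)\|\le e^{C/T}\|u_1^f(s)\|$. By (R), the first formula in (2.2) defines a bounded operator on $L^2$. The second formula follows from
$$\langle u_2^f(t),v_2^{f'}(t)\rangle=\int u_2^ff'=\int u_1^ff'=\langle u_1^f(s),v_1^{f'}(s)\rangle .$$
For $s<s'<t'<t$, density gives $K(t,s)=H_2(t,t')K(t',s')H_1(s',s)$, where $H_j$ are the heat propagators. This proves smoothness and (2.1). ∎

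## 3. Reduction to a local theorem

**Theorem 6.** *Near $0\in\mathbb R^{1+n}$, let $P_j=\partial_t-a_j^{ik}\partial_i\partial_k$ have smooth real coefficients with $a_j(0)=\mathrm{Id}$, and heat kernels $H_j$ as in (G). Let $U=\{\xi_0<0\}$, where $\xi_0$ is smooth, $\xi_0(0)=0$ and $\nabla_x\xi_0(0)=e_1$. Suppose that $a_1=a_2$ on $U$, and that a kernel $K$ satisfies (2.1) and*
$$K=H_1\ \text{ if }(t,x)\in U,\qquad K=H_2\ \text{ if }(s,y)\in U .$$
*Then $a_1=a_2$ near $0$.*

Here adjoints refer to Lebesgue measure. Theorem 6 is proved in §§4–6.

*Proof of Theorem 2.* Let $\mathcal U\subset I\times M_1^\circ$ be the set of points near which there is a local gauge equivalence into $I\times M_2^\circ$ satisfying
$$u_1^f=e^{-\omega}u_2^f\circ\Phi,\qquad v_1^f=e^{\omega}v_2^f\circ\Phi\qquad(f\in\mathcal F).\tag{3.1}$$
This set is open and contains $I\times O$. By (R), evaluations at distinct interior points of a time slice are linearly independent. Hence the local pairs $(\Phi,\omega)$ are unique, they patch together, and $\Phi$ is injective. By (2.2) and (R),
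$$K(\Phi(p);\cdot)=e^{\omega(p)}H_1(p;\cdot),\qquad K(\cdot\,;p)=e^{\omega(p)}H_2(\cdot\,;\Phi(p))\qquad(p\in\mathcal U).\tag{3.2}$$

*A contact point.* Suppose $\mathcal U$ misses a point of a slice $\{t_0\}\times M_1^\circ$. In a chart, choose $(t_0,x_0)\in\mathcal U$ very close to such a point, and $\delta>0$ with $[t_0-\delta,t_0+\delta]\times\{x_0\}\subset\mathcal U$. Increase $r$ until the ellipsoid
$$U=\{|x-x_0|^2/r^2+(t-t_0)^2/\delta^2<1\}$$
first touches the complement of $\mathcal U$, at a point $p_1$. This point is off the axis, so the normal to $U$ there has a nonzero spatial part.

*Its partner.* Let $p_2$ be a limit point of $\Phi(p)$ as $p\to p_1$ in $\mathcal U$. Choose $f_0,f'$ with $u_1^{f_0}(p_1)>0$ and $v_1^{f'}(p_1)\ne0$. By (3.1), $(u_2^{f_0}v_2^{f'})(p_2)\ne0$. So $p_2$ is interior, and $u_2^{f_0}(p_2)>0$. Moreover,
$$(u_1^f/u_1^{f_0})(p_1)=(u_2^f/u_2^{f_0})(p_2)\qquad(f\in\mathcal F).$$
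By (R) this determines $p_2$, so $\Phi(p)\to p_2$. Since $\Phi$ is injective, neither $p_j$ lies in $I\times O$.

*Coordinates.* Choose $f_1,\dots,f_n$ so that the ratios $x^i=u_1^{f_i}/u_1^{f_0}$ vanish at $p_1$ and have orthonormal spatial differentials there, with $dx^1$ the outward spatial conormal of $U$. Each $\Phi_t$ is a local isometry, so the corresponding ratios on $M_2$ have orthonormal differentials at $p_2$.

Use these ratios as coordinates, and conjugate $P_j$ by $u_j^{f_0}$. The resulting operators annihilate $1,x^1,\dots,x^n$, so they have the form $\partial_t-a_j^{ik}\partial_i\partial_k$. On $U$ the gauge equivalence becomes the identity, and (3.2) becomes the hypothesis of Theorem 6.

Thus $a_1=a_2$ near $0$. By (UC), (3.1) extends to a neighborhood of $p_1$. Hence $p_1\in\mathcal U$, a contradiction. So $\mathcal U=I\times M_1^\circ$, and by symmetry $\Phi$ is onto $I\times M_2^\circ$.

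*The boundary.* Each $\Phi_t$ is an isometry of the interiors, so it preserves the distance $r$ to the boundary. In boundary normal coordinates it has the form $(x',r)\mapsto(\phi_t(x'),r)$. Reading off $\phi_t$ at a fixed $r>0$ shows that $\Phi$ is smooth up to the boundary.

Finally, take $0\le f\not\equiv0$ supported at early times. By Hopf's lemma, $u_1^f$ and $u_2^f$ vanish simply at the boundary at later times. Hence $e^\omega=(u_2^f\circ\Phi)/u_1^f$ is smooth and positive up to the boundary. ∎

## 4. Localizing the kernel

In §§4–6 we work under the hypotheses of Theorem 6. The first step replaces the constant in $e^{C/T}$ by $o(r^2)$ at distance $r$ from the contact point.

**Proposition 7.** *For every $\epsilon>0$ there is $C_\epsilon$ such that, for all sufficiently small $r$,*
$$|K|\le C_\epsilon r^{-n}\exp\frac{\epsilon r^2-\kappa|x-y|^2}{4T}\qquad(|x|,|y|\le r,\ \ |t|,|s|\le r^2).$$

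We use a form of Hörmander's bracket condition as a maximum principle for the pair of equations.

**Lemma 8.** *Let $Y=(t,x,s,y)$ range over a fixed ball about $0$, and let $h\to0$ along a sequence. Suppose that $a_{j,h}\to\mathrm{Id}$ and $\phi_h\to\phi$ in $C^\infty$, with $\phi_h$ real, and that*
$$h\partial_tu_h=h^2a_{2,h}^{ik}\partial_{x_i}\partial_{x_k}u_h,\qquad -h\partial_su_h=h^2\partial_{y_i}\partial_{y_k}(a_{1,h}^{ik}u_h),$$
$$|u_h|\le e^{\phi_h/h},\qquad |u_h(0)|\ge e^{(\phi_h(0)-o(1))/h}.$$
*Then there are $\zeta,\eta\in\mathbb C^n$ such that, at $0$,*
$$\operatorname{Re}\zeta=\nabla_x\phi,\quad \operatorname{Re}\eta=\nabla_y\phi,\quad \operatorname{Re}(\zeta\cdot\zeta)=\phi_t,\quad \operatorname{Re}(\eta\cdot\eta)=-\phi_s,\tag{4.1}$$
*and $\phi''(Z,\bar Z)\ge0$ for every vector*
$$Z=\alpha_1(\partial_t-2\zeta\cdot\partial_x)+\alpha_2(-\partial_s-2\eta\cdot\partial_y),\qquad\alpha\in\mathbb C^2 .$$

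*Proof.* Fix $\delta>0$ and a cutoff $\theta$ equal to $1$ near $0$. Put $\tilde\phi_h=\phi_h+\delta|Y|^2$ and $w=\theta e^{-\tilde\phi_h/h}u_h$. Interior estimates on cubes of side $h$ give $|\nabla w|\le C/h$, so $\|w\|_{L^2}\ge e^{-o(1)/h}$.

Normalize $w$ in $L^2$. It concentrates at $Y=0$, and $L_jw=O(e^{-c/h})$, where $L_1,L_2$ are the two equations conjugated by $e^{\tilde\phi_h/h}$. The parabolic $L^2$ estimate gives $\|h\nabla_Yw\|\le C$. A subsequence therefore has a semiclassical measure $\mathsf m$ of mass one [Zw, Ch. 5]. It is supported over $Y=0$ in the joint characteristic set, where (4.1) holds.

Let $L=\alpha_1L_1+\alpha_2L_2$, and let $A$ quantize a compactly supported symbol $b$. Then
$$([L^*,L]Aw,Aw)\le\|LAw\|^2=O(h^2).$$
The principal symbol of $h^{-1}[L^*,L]$ tends to $-2\tilde\phi''(Z,\bar Z)$, where $\tilde\phi=\phi+\delta|Y|^2$. Hence $\int|b|^2\tilde\phi''(Z,\bar Z)\,d\mathsf m\ge0$ for all $b$ and $\alpha$. Choose a point of $\operatorname{supp}\mathsf m$ and let $\delta\to0$, noting that (4.1) defines a compact set. ∎

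*Proof of Proposition 7.* **The barrier.** Let $D$ be a small closed ball about $0$ with $U$ removed. Put $\xi=\xi_0+|x|^2+t^2$, so that $\xi\ge|x|^2+t^2$ on $D$. Define
$$\rho(p)=(p_1^2+4p_1p_2+p_2^2)^{1/2},\qquad \varrho=\rho\big(r+\xi(t,x),\,r+\xi(s,y)\big).$$
On $D\times D$ we have $\varrho\ge\sqrt6\,r$. At a point with $p_1,p_2\ge0$ and $\rho(p)=1$, direct calculation gives
$$\rho_j:=\partial_j\rho\in[1,2],\qquad \rho''p=0,\qquad \rho''(W,W)=-3\ \text{ for }W=(\rho_2,-\rho_1).\tag{4.2}$$

Let $m\in(2,3]$ be an exponent, to be chosen depending only on $\epsilon$. For an integer $k$ and $0<r\le1/k$, consider the inequality
$$|K|\le C_1r^{-n}e^{\varphi_r},\qquad \varphi_r=\frac{\epsilon\varrho^2+A_k\varrho^m-\kappa|x-y|^2}{4T}+k\log\frac\varrho r .\tag{4.3}$$
By (G), we can fix $C_1=C_1(\epsilon)\ge1$ so that (4.3) holds whenever $\varrho\ge r$ and one of the two points lies in $U$. By (2.1), we can fix $A_k>0$ so that it holds on $D\times D$ wherever $\varrho\ge1/k$. In particular it holds on all of $D\times D$ when $r=1/k$.

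We claim that, for some $k$, (4.3) holds on $D\times D$ for all $r\le1/k$. In the region of the proposition we have $\varrho\le8r$ on $D\times D$. Since $m>2$, the claim proves the proposition with $65\epsilon$ in place of $\epsilon$, which suffices.

**Near contact.** Suppose the claim fails for every $k$. Let $r_k>0$ be the supremum of the values of $r$ for which (4.3) fails. Then (4.3) holds at $r=r_k$. Put
$$N=\frac{2\epsilon\varrho^2+mA_k\varrho^m}{4T}+k .$$
This increases with $r$, and $\partial_r\varphi_r\le2N/r$. Take a point of failure for an $r$ sufficiently close to $r_k$. At this point $(t_k,x_k,s_k,y_k)\in D\times D$, with all quantities evaluated at $r=r_k$,
$$\varrho_k\le2/k,\qquad N_k\ge k,\qquad |K|\ge C_1r_k^{-n}e^{\varphi_{r_k}-N_k/k}.$$
These points tend to $0$. Define
$$\gamma_k=\frac{\varrho_k^2}{N_kT_k}\le\frac2\epsilon,\qquad b_k=\frac{\varrho_k(x_k-y_k)}{N_kT_k}.$$
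Pass to a subsequence along which $\gamma_k\to\gamma$ and $(r_k+\xi(t_k,x_k),\,r_k+\xi(s_k,y_k))/\varrho_k\to p$.

Center the variables at the chosen point. Rescale space by $\varrho_k$ and time by $\varrho_k^2/N_k$, and mark the new variables with primes. The equations for $K$ take the form in Lemma 8, with $h=1/N_k$. On a fixed small ball, $T>0$ and $\varrho\ge\varrho_k/2\ge r_k$. So (4.3) holds throughout that ball, both inside and outside $D\times D$.

With $V=x'-y'$, the function $|x-y|^2/(N_kT)$ equals, up to a constant, the convex function
$$G_k=2b_k\cdot V-|b_k|^2T'+\frac{\gamma_k|V-T'b_k|^2}{1+\gamma_kT'} .$$

If $|b_k|\to\infty$ along a subsequence, rescale with $N_k|b_k|$ in place of $N_k$. The limiting weight is then $-\frac\kappa4(2e\cdot V-T')$ for a unit vector $e$. Condition (4.1) would give $\kappa/4\le\kappa^2/4$, which is false.

So we may assume $b_k\to b$. Since $\xi(t,x)-\xi(s,y)=x_1-y_1+o(|x-y|)+O(T)$ near $0$, we have $b\cdot e_1=\gamma(p_1-p_2)$. Up to a constant, the limiting weight is
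$$\phi=F\big(\rho(p+(x_1',y_1')),\,1+\gamma T'\big)-\frac\kappa4G,\qquad F(\rho,\theta)=\frac{c_1\rho^2/2+c_2\rho^m/m}{\theta}+c_3\log\rho,$$
where $G=\lim G_k$, $c_i\ge0$ and $c_1+c_2+c_3=1$.

**A negative direction.** Take $\zeta,\eta$ from Lemma 8. Then
$$\operatorname{Re}\zeta=\rho_1e_1-\kappa b/2,\qquad \operatorname{Re}\eta=\rho_2e_1+\kappa b/2,\qquad \phi_{t'}=-\phi_{s'}\ge\kappa|b|^2/4-\gamma .$$
By (4.1) and $\kappa<1$, we get $|\zeta_1|+|\eta_1|\le C(\epsilon)$, uniformly in $m$. Put $c=\gamma(\alpha_1+\alpha_2)$. Then $Z(1+\gamma T')=c$ and
$$Z\binom{x_1'}{y_1'}=cp-\begin{pmatrix}2\zeta_1+\gamma p_1&\gamma p_1\\ \gamma p_2&2\eta_1+\gamma p_2\end{pmatrix}\binom{\alpha_1}{\alpha_2}.$$
The real parts of the diagonal entries are
$$2\rho_1+\gamma\big((1-\kappa)p_1+\kappa p_2\big),\qquad 2\rho_2+\gamma\big(\kappa p_1+(1-\kappa)p_2\big).$$
Their product is at least $4+\gamma^2p_1p_2$, so the determinant has modulus at least $4$. We can therefore choose $|\alpha|\le C(\epsilon)$ so that $Z(x_1',y_1')=cp+W$. Then $Z\rho=c$. Using (4.2), $F_\rho(1,1)=1$ and the convexity of $G$, we obtain
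$$\phi''(Z,\bar Z)\le-3+|c|^2\frac{d^2}{d\lambda^2}F(\lambda,\lambda)\Big|_{\lambda=1}\le-3+C(\epsilon)(m-2).$$
For $m$ close to $2$ this contradicts Lemma 8. ∎

## 5. A Carleman estimate in Fock space

We work with functions of $(t,x,z)$, where $|t|,|x|<1$ and $z\in\mathbb R^n$, and with parameters $0<r\le1\le\tau$. Put
$$c_i=\partial_{z_i}+z_i/2,\qquad c_i^*=-\partial_{z_i}+z_i/2,\qquad \mathcal N=c^*\cdot c,\qquad N_\tau=\mathcal N+\tau^2 .$$
Give weight $1$ to $\tau$, $z_i$ and $\partial_{z_i}$, and weight $2$ to $\partial_{x_i}$.

Let $\mathcal A_j$ denote the sums of monomials of weight at most $j$ whose coefficients $b(t,x,z)$ have $b$ and $r^{-1}\nabla_zb$ bounded, together with a sufficiently large fixed number $k_1$ of derivatives. All bounds are uniform in the parameters. Then
$$\mathcal A_{j-1}\subset\tau^{-1}\mathcal A_j,\qquad [\mathcal A_i,\mathcal A_j]\subset\mathcal A_{i+j-2}+r\mathcal A_{i+j-1},\qquad[\partial_t,\mathcal A_j]\subset\mathcal A_j,\tag{5.1}$$
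where each commutator uses finitely many of these derivatives.

Set $\|w\|_j=\|(N_\tau+|D_x|)^{j/2}w\|_{L^2}$. Splitting monomials shows that $|(Aw,w)|\le C\|w\|_i\|w\|_j$ for $A\in\mathcal A_{i+j}$ when $j$ is even.

**Lemma 9.** *Let $B=e^{x_1}c^*\cdot(\nabla_x-e_1N_\tau)$ and*
$$\mathcal L=\partial_t-2r^{-1}B+\eta r^{-1}A_3-a^{ik}(t,x)\partial_i\partial_k+A_4 .$$
*Assume that $A_j\in\mathcal A_j$, that $A_4$ has order at most one in $\partial_x$, and that $a\in\mathcal A_0$ is real with $a\ge\frac12\mathrm{Id}$. If $\eta$, $r$ and $1/\tau$ are small enough, then*
$$\|w\|_2\le Cr\|\mathcal Lw\|+Cr^2\|N_\tau^2w\|$$
*for all smooth $w$ that are compactly supported in $(t,x)$ and Schwartz in $z$.*

*Proof.* **The model commutator.** Write the symbol of $c$ as $\alpha+i\beta$, with $\alpha=z/2$, and that of $\nabla_x$ as $i\xi$. Put $\nu=|\alpha|^2+|\beta|^2+\tau^2$ and $\zeta=i\xi-\nu e_1$, so that $B$ has symbol $e^{x_1}\bar c\cdot\zeta$. The weight-four symbol of $[B^*,B]$ is
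$$|\partial_{\bar c}B|^2-|\partial_cB|^2-2\operatorname{Re}\big(\overline{\partial_\zeta B}\cdot\partial_xB\big)=e^{2x_1}\big(|\zeta|^2-4\operatorname{Re}(c_1\,\bar c\cdot\zeta)\big).$$
Here we used $\partial_{\bar c}B=e^{x_1}(\zeta-\bar c_1c)$ and $\partial_cB=-e^{x_1}\bar c_1\bar c$. Since $\operatorname{Im}(\bar c\cdot\zeta)=\alpha\cdot\xi+\beta_1\nu$, we have the key identity
$$|\zeta|^2-4\operatorname{Re}(c_1\bar c\cdot\zeta)=|\xi+2\beta_1\alpha|^2+\nu^2+4\beta_1^2(|\beta|^2+\tau^2)-4\alpha_1\operatorname{Re}(\bar c\cdot\zeta).$$
The first three terms are sums of squares of polynomials of weight two. Quantizing them gives
$$[B^*,B]\in\sum_lQ_l^*Q_l-e^{x_1}z_1(B+B^*)+\mathcal A_3,\qquad\sum_l\|Q_lw\|^2\ge c_0\|w\|_2^2 .\tag{5.2}$$
For the lower bound, the term $\nu^2$ controls $N_\tau w$, and the first square then controls $\nabla_xw$.

**The perturbation.** Let $S=(\mathcal L+\mathcal L^*)/2$. Then
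$$\|\mathcal Lw\|^2\ge\|Sw\|^2+\tfrac12([\mathcal L^*,\mathcal L]w,w).$$
By (5.1),
$$r^2[\mathcal L^*,\mathcal L]\in4[B^*,B]+\eta\mathcal A_4+r\mathcal A_5+r^2\mathcal A_6+r^3\mathcal A_7,\qquad B+B^*\in-rS+\eta\mathcal A_3+r\mathcal A_4 .$$
Put $X=\|w\|_2$, $Y=r^2\|w\|_4$ and $Y_0=r^2\|N_\tau^2w\|$. We have $r\|w\|_3\le(XY)^{1/2}$ and $\|z_1w\|\le CX/\tau$. With (5.2), this gives
$$\begin{aligned}r^2\|\mathcal Lw\|^2\ge{}&r^2\|Sw\|^2+\big(2c_0-C\eta-C/\tau\big)X^2-C\tau^{-1}X\,r\|Sw\|\\&-C\big(X^{3/2}Y^{1/2}+XY+X^{1/2}Y^{3/2}\big).\end{aligned}$$
Hence
$$X+r\|Sw\|\le C(r\|\mathcal Lw\|+Y).\tag{5.3}$$

**Removing the $x$-derivatives from $Y$.** The only second $x$-derivatives in $S$ are the elliptic term $-a^{ik}\partial_i\partial_k$. The elliptic estimate in $x$, followed by Cauchy–Schwarz for the commuting operators $N_\tau$ and $|D_x|$, gives
$$\begin{aligned}Y&\le C\big(r^2\|Sw\|+r\|N_\tau^{1/2}w\|_2+r^2\|N_\tau w\|_2\big)\\&\le C\big(r^2\|Sw\|+X^{1/2}(YY_0)^{1/4}+(YY_0)^{1/2}\big).\end{aligned}$$
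So $Y\le Cr^2\|Sw\|+\delta X+C_\delta Y_0$ for every $\delta>0$. Insert this in (5.3) and absorb. ∎

## 6. Proof of Theorem 6

### 6.1. Normalization and a Gaussian transform

Put $F=K-H_1$. Dilate space by $10/r$ and time by $100/r^2$, treating the kernels as densities in $y$. The constant in (G) does not change.

As $r\to0$, the coefficients tend to $\mathrm{Id}$. By Proposition 7 and interior estimates, $F$ has subsequential limits on $t>s$. Each limit solves the flat heat equation in $(t,x)$ and vanishes for $x_1<0$, so it is zero.

Now fix any $\epsilon>0$ and $k_0$. Use this convergence for $T$ bounded below, and Proposition 7 with a smaller $\epsilon$ for small $T$. After one fixed dilation we have, for $|t|,|s|,|x|,|y|\le9$,
$$\|a_j-\mathrm{Id}\|_{C^{k_0}}\le\epsilon,\qquad |F|\le\epsilon\exp\frac{\epsilon-\kappa|x-y|^2}{4T},\qquad F=0\ \text{ for }x_1\le-\tfrac12 .\tag{6.1}$$
We take $k_0$ large, depending only on $n$. The number $\epsilon$ is chosen last, and **no constant below depends on it**.

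Let $\vartheta(y)$ equal $1$ for $|y|\le4$ and $0$ for $|y|\ge5$. Modify $a_1$ for $|y|\ge7$ so that it equals $\mathrm{Id}$ for $|y|\ge8$. For $|t|,|x|\le3$ and $0<R\le1$, define
$$[G](t,x,z;R)=R^ne^{|z|^2/4}\,G(t,x;\,t-R^2/2,\,x+Rz),\qquad u(R)=[\vartheta F].$$
The equation $P_1^*(\vartheta F)=0$ fails only where $|x-y|\ge1$. By (6.1) and interior estimates, the transform of the error is $O(e^{-1/(10R^2)})$, together with the finitely many derivatives and $z$-moments that we use. We call such errors *negligible*.

Up to negligible errors, the chain rule gives the following for $G=\vartheta F$ and for its $x$-derivatives:
$$[\partial_{x_i}G]=(\partial_i+R^{-1}c_i^*)[G],\qquad[\partial_tG]=(\partial_t+R^{-2}c_i^*c_k^*\tilde a^{ik})[G],\qquad R\partial_R[G]=-\mathcal V[G].\tag{6.2}$$
Here
$$\tilde a=a_1(t-R^2/2,x+Rz),\qquad \mathcal V=\mathcal N-c_i^*c_k^*(\tilde a^{ik}-\delta^{ik}).$$
To check these, use $[\partial_yG]=-R^{-1}c^*[G]$ and $z\cdot c^*=\mathcal N+n+c^*\cdot c^*$.

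At fixed $(t,x)$, write $|u|_j=\|(1+\mathcal N)^{j/2}u\|_{L^2_z}$. The operator $\mathcal V-\mathcal N$ has weight two and size $O(\epsilon)$. The last equation in (6.2) therefore gives
$$R\partial_R|u|_j^2+|u|_{j+1}^2\le2|u|_j^2\qquad(j\le4),$$
up to the square of a negligible error. It follows that, up to negligible errors,
$$|u(R)|_0\le\frac R{R'}|u(R')|_0\quad(R'\le R),\qquad |u(R)|_{j+2}\le\frac Cd|u(e^{-d}R)|_j\quad(0<d\le1,\ j=0,2).\tag{6.3}$$

Let $\psi=1-x_1-x_2^2-\dots-x_n^2-t^2$. For $0\le\sigma\le\frac12$, the sets $\Omega_\sigma=\{\psi>\sigma,\ x_1>-1\}$ are uniformly Lipschitz neighborhoods of $0$. Our induction hypothesis is
$$\mathcal H(\chi,\sigma):\qquad\|u(R)\|_{L^2(\Omega_\sigma\times\mathbb R^n)}\le e^{\chi^2/R^2}\quad\text{for }0<R\le\chi .$$
We show that it makes $a_1-a_2$ much smaller than $\chi$, and that this in turn allows $\chi$ to be halved.

### 6.2. The second-moment estimate

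**Lemma 10.** *For small $\chi$, $\mathcal H(\chi,\sigma)$ implies $\|a_1-a_2\|_{C^{k_1}(\Omega_\sigma)}\le\chi^{7/4}$.*

*Proof.* Let $P_1v=0$ on $|s|\le5$, $|y|\le6$, with sufficiently many derivatives bounded. Put $J(t,x,s)=\int\vartheta K\,v(s,y)\,dy$. Then
$$\partial_sJ=-\int K\,[a_1^{ik}\partial_i\partial_k,\vartheta]v\,dy .$$
For $|x|\le3$ this solves the $P_2$-equation and is $O(e^{-c/T})$, with its derivatives. Hence
$$Wv:=\lim_{s\uparrow t}J=J(t,x,-4)+\int_{-4}^t\partial_sJ\,ds$$
solves $P_2Wv=0$. Interior estimates bound its derivatives on $\Omega_0$.

The same construction with $H_1$ in place of $K$ returns $v$. Therefore
$$(Wv-v)(t,x)=\int\vartheta F\,v\,dy\,\Big|_{s=t-\chi^2/2}+O(e^{-c/\chi^2}),\tag{6.4}$$
and $Wv=v$ for $x_1<-\frac12$. An affine function $l(y)$ solves both equations, so $Wl=l$ by (UC).

We may thus subtract from $v$ in (6.4) its spatial affine Taylor polynomial at $(t,x)$. The remainder at $y=x+\chi z$ is $O(\chi^2(1+|z|^2))$, so $|Wv-v|\le C\chi^2(|u(\chi)|_0+1)$. This gives
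$$\|Wv-v\|_{L^2(\Omega_\sigma)}\le C\chi^2 .$$
If $k_0$ is large, interpolation yields $\|Wv-v\|_{C^{k_1+2}(\Omega_\sigma)}\le C\chi^{15/8}$.

Now $P_2(Wv-v)=(a_2-a_1)^{ik}\partial_i\partial_kv$. Solving a Cauchy problem with a source of size $O(\epsilon)$ gives solutions $v=y_iy_k+2\delta_{ik}s+O(\epsilon)$. Their Hessians uniformly span the symmetric matrices, and the lemma follows. ∎

### 6.3. Halving the radius

**Lemma 11.** *There are $\beta,A_0>0$ such that, for small $\chi$ and $\epsilon$, $\mathcal H(\chi,\sigma)$ implies $\mathcal H(\chi/2,\sigma+A_0\chi^\beta)$.*

*Proof.* **Step 1: a variable radius.** We will fix $L$ large, and then $\tau_0$ large. Put $\beta=1/(100L\tau_0^2)$ and $\delta=\chi^\beta$. On $\Omega_{\sigma+\delta/2}$ define
$$h=L\log\frac{\psi-\sigma}\delta,\qquad \ell=\frac1{|\nabla_xh|}\approx\frac{\psi-\sigma}L .$$
Then $2^{-L}\le e^h\le(2/\delta)^L$. Fix $0<\lambda_0\le\chi$, and put
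$$E=\chi^2/\lambda_0^2\ge1,\qquad\tau^2=\tau_0^2+\chi E .$$
For $\lambda_0/e\le\lambda\le\lambda_0$, let
$$R=\lambda e^{-h(t,x)},\qquad w_\lambda=e^{\tau^2h}u(R).$$
For small $\chi$ we have $e^{\tau^2h}\le\chi^{-1/10}e^E$.

By (6.2), $P_2$ acts on $w_\lambda$ as
$$\mathcal L=\partial_t-h_t(\mathcal V+\tau^2)+R^{-2}c_i^*c_k^*\tilde a^{ik}-a_2^{ik}\mathcal D_i\mathcal D_k,\qquad \mathcal D_i=\partial_i-h_i(\mathcal V+\tau^2)+R^{-1}c_i^* .$$
Since $P_2F=(a_2-a_1)^{ik}\partial_i\partial_kH_1$, Lemma 10 and (G) give $|[\vartheta P_2F]|\le C\chi^{7/4}R^{-2}e^{-|z|^2/8}$. Consequently,
$$\|R\mathcal Lw_\lambda\|_{L^2(\Omega_{\sigma+\delta/2}\times\mathbb R^n)}\le e^{2E}.\tag{6.5}$$

**Step 2: applying Lemma 9.** Take a point with $\psi-\sigma\ge\delta$ and $x_1\ge-\frac12$, and let $\ell_*,R_*$ be the values of $\ell,R$ there. Center at this point, and rescale $x$ by $\ell_*$ and $t$ by $\ell_*^2$. Rotate $x$ and $z$ together so that $\nabla_xh$ points along $e_1$. On the unit cylinder we then have, with derivatives,
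$$h=\mathrm{const}+x_1+O(1/L),\qquad R/\ell_*=re^{-x_1}(1+O(1/L)),\qquad r:=R_*/\ell_*\le CL\chi/\delta .$$

Expand $\ell_*^2\mathcal L$. Apart from $\partial_t$, there are three kinds of terms.

* The cross terms in $-a_2^{ik}\mathcal D_i\mathcal D_k$ containing one factor $R^{-1}c^*$ give $-2r^{-1}B$, with an error in $(\epsilon+1/L+1/\tau)\,r^{-1}\mathcal A_3$.
* The terms containing $R^{-2}$ combine to $(\ell_*/R)^2c_i^*c_k^*(\tilde a-a_2)^{ik}$. By Taylor's formula, $\tilde a-a_1(t,x)\in\epsilon R\mathcal A_1$. Since $\lambda_0\tau\ge\chi^{3/2}$, Lemma 10 gives $a_1-a_2\in\chi^{1/8}R\tau\mathcal A_0$. So these terms lie in $(\epsilon+\chi^{1/8})\,r^{-1}\mathcal A_3$.
* The remaining terms are $-a_2^{ik}\partial_i\partial_k$ and an element of $\mathcal A_4$ of order at most one in $\partial_x$.

The coefficient bounds are independent of $L$ and of the point. Indeed, $z$-derivatives of the coefficients produce a factor $R\le Cr$. Their $(t,x)$-derivatives produce the displacement from $x$ of the spatial argument of $a_1$, which is bounded wherever $a_1$ is nonconstant. Thus Lemma 9 applies once $L$ and $\tau_0$ are large and $\chi$ and $\epsilon$ are small.

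Sum the resulting estimates using a partition of unity on such cylinders, with bounded overlap. For a cutoff $\theta(t,x)$,
$$[\mathcal L,\theta]=\theta_t-a_2^{ik}(2\theta_i\mathcal D_k+\theta_{ik}).\tag{6.6}$$
So the partition contributes at most $C(\tau^{-1}+\chi/\delta)(\|N_\tau w\|+\|\ell\nabla_xw\|)$, which is absorbed. We obtain
$$\|N_\tau w\|\le C\|R\ell\,\mathcal Lw\|+C\|(R/\ell)^2N_\tau^2w\|\tag{6.7}$$
for $w$ supported in $\{\psi-\sigma\ge\delta,\ x_1\ge-\frac12\}$. From now on $L$ and $\tau_0$ are fixed, and constants may depend on them.

**Step 3: the cutoff.** Let $\theta$ be a function of $(\psi-\sigma)/\delta$ that equals $0$ below $1$ and $1$ above $2$. On the shell $\Sigma=\{\delta/2<\psi-\sigma<3\delta\}$ we have $|h|\le C$, so $R$ is comparable to $\lambda_0$. Hence (6.3) and $\mathcal H(\chi,\sigma)$ give $\|N_\tau w_\lambda\|_\Sigma\le e^{CE}$.

Also,
$$R^2\mathcal L=R^2\partial_t-R^2a_2^{ik}\partial_i\partial_k+V_2\cdot R\nabla_x+V_4,$$
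where $V_j$ has weight at most $j$, bounded coefficients, and no $x$-derivatives. Pair $R^2\mathcal Lw_\lambda$ with $w_\lambda$ times the square of a cutoff supported in $\Sigma$. Using (6.5), we get $\|R\nabla_xw_\lambda\|\le e^{CE}$ on $\operatorname{supp}\nabla\theta$.

Now apply (6.7) to $\theta w_\lambda$. By (6.5) and (6.6),
$$m(\lambda):=\|N_\tau\theta w_\lambda\|\le e^{CE}+C\lambda_0^2\delta^{-2}\|N_\tau^2\theta w_\lambda\| .$$

**Step 4: removing the last term.** Take $d=\lambda_0^2/\chi=\chi/E$, so that $\tau^2\le1/d$. By (6.3),
$$\|N_\tau^2\theta w_\lambda\|\le Cd^{-1}m(e^{-d}\lambda)+e^{CE}.$$
Since $C\lambda_0^2\delta^{-2}d^{-1}=C\chi\delta^{-2}\le e^{-1}$, it follows that
$$m(\lambda)\le e^{CE}+e^{-1}m(e^{-d}\lambda)\qquad(e^{d-1}\lambda_0\le\lambda\le\lambda_0).\tag{6.8}$$

On the other hand, $R\ge\delta^L\lambda_0/C$ everywhere. So (6.3) and $\mathcal H(\chi,\sigma)$ give the crude bound $m(\lambda)\le\exp(C\delta^{-2L}E)$ on $[\lambda_0/e,\lambda_0]$. Iterate (6.8) $\lfloor1/d\rfloor=\lfloor E/\chi\rfloor$ times. Because $\delta^{-2L}\le\chi^{-1/50}$, the contribution of the crude bound is at most $1$. Hence
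$$m(\lambda_0)\le e^{C_*\chi^2/\lambda_0^2}\qquad(0<\lambda_0\le\chi),\tag{6.9}$$
with $C_*$ independent of $\chi$, $\sigma$ and $\lambda_0$.

**Step 5: returning to a constant radius.** Now let $R\le\chi$ be constant, and let $A_0\ge2^L$ be a power of two. For dyadic $A\ge A_0$, use (6.9) on the set $\{A\le e^h<2A\}$, with $\lambda_0=\min(\chi,AR)$. On this set $\lambda_0e^{-h}\in[R/(2A),R]$ and $e^{\tau^2h}\ge A^{\tau_0^2}$. The first inequality of (6.3) gives
$$\|u(R)\|_{\{e^h\ge A_0\}}\le\sum_{A\ge A_0}2A^{1-\tau_0^2}\exp\Big(C_*+\frac{C_*\chi^2}{A_0^2R^2}\Big)+Ce^{-1/(10R^2)}.$$
For a large fixed $A_0$, the right side is at most $e^{\chi^2/(4R^2)}$. Finally, $e^h\ge A_0$ on $\Omega_{\sigma+A_0\delta}$. ∎

### 6.4. Conclusion

Choose $\chi_0$ so small that Lemmas 10 and 11 apply for $\chi\le\chi_0$, and that $A_0\sum_{j\ge0}(2^{-j}\chi_0)^\beta\le\frac12$. Then choose $\epsilon\le\chi_0^2$ small.

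By (6.1), $|u(R)|_0\le C\epsilon\,e^{\epsilon/(2R^2)}$, so $\mathcal H(\chi_0,0)$ holds. Lemma 11 gives $\mathcal H(2^{-j}\chi_0,\frac12)$ for every $j$. By Lemma 10, $a_1=a_2$ on $\Omega_{1/2}$, which is a neighborhood of $0$. This proves Theorem 6, and with it Theorem 2. ∎

## 7. Boundary data

*Proof of Theorem 1.* **Normal form.** After a time-dependent diffeomorphism fixing $\partial M_j$, the boundary normal coordinates $(x',r)$ are independent of time. Conjugating by $e^{\omega_j}$, with $\omega_j=0$ on the boundary, removes the first-order term in $\partial_r$. Thus, near $\Gamma$,
$$P_j=\partial_t-\partial_r^2-g_j^{\alpha\beta}\partial_\alpha\partial_\beta+b_j^\alpha\partial_\alpha+c_j,\qquad\Lambda_jf=\mu_j(-\partial_r+k_j)u,\qquad k_j=\partial_\nu\omega_j .$$

**Boundary jets.** We adapt the standard argument of [LU]. Take $f=\theta(t,x')e^{i(N^2\sigma t+N\xi\cdot x')}$ with $\sigma\ne0$. Put
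$$\lambda=\big(i\sigma+g^{\alpha\beta}|_{r=0}\,\xi_\alpha\xi_\beta\big)^{1/2},\qquad\operatorname{Re}\lambda>0,\qquad\varrho=Nr.$$
Taylor expansion of the coefficients in $r$ gives a formal solution
$$e^{i(N^2\sigma t+N\xi\cdot x')}\sum_{l\ge0}N^{-l}u_l(t,x',\varrho),\qquad u_0=\theta e^{-\lambda\varrho}.$$
For $l\ge1$, $u_l$ is obtained by inverting $\lambda^2-\partial_\varrho^2$ with $u_l|_{\varrho=0}=0$, and it is a polynomial in $\varrho$ times $e^{-\lambda\varrho}$. Truncating, cutting off in $r$ and using parabolic regularity shows that this series gives the asymptotic expansion of $\Lambda f$.

The leading amplitude is $N\mu\lambda\theta$. It determines $\mu$ and $g|_{r=0}$.

Let $g_{(l)},b_{(l)},c_{(l)}$ denote the differences between the coefficients of $r^l$ for the two operators, taken to be zero for negative indices. Fix $l\ge1$, and suppose $g_{(i)}$, $b_{(i-1)}$ and $c_{(i-2)}$ vanish for $i<l$. Then the difference $w$ of the two terms $u_l$ solves
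$$(\lambda^2-\partial_\varrho^2)w=-Q\,\theta e^{-\lambda\varrho},\qquad Q=g_{(l)}(\xi,\xi)\varrho^l+i\,b_{(l-1)}\cdot\xi\,\varrho^{l-1}+c_{(l-2)}\varrho^{l-2}.$$
Multiply by $e^{-\lambda\varrho}$ and integrate to find $\partial_\varrho w|_{\varrho=0}$. Equality of the boundary maps gives
$$(k_1-k_2)\mathbf 1_{l=1}+\int_0^\infty Q\,e^{-2\lambda\varrho}\,d\varrho=0 .$$
For fixed $\xi$, this is a polynomial identity in $1/\lambda$ as $\sigma$ varies, so each coefficient vanishes. By induction, $k_1=k_2$ and the two operators have the same Taylor series on $I\times\Gamma$.

**A common cap.** Take a small nonzero $\varpi\in C_c^\infty(\Gamma)$ with $\varpi\ge0$. Enlarge both manifolds by $\{-\varpi\le r\le0\}$, and extend the operators by the same smooth coefficients. Let $O=\{-\varpi<r<0\}$.

For $f\in C_c^\infty(I\times O)$, the trace of $u_1^f$ on $\partial M_1$ is supported in $\operatorname{supp}\varpi$ and vanishes at early times. Solve the $P_2$-equation in $M_2$ with this trace. By causality and $\Lambda_1=\Lambda_2$, the normal derivatives agree on $\Gamma$. This solution therefore glues to $u_1^f|_{I\times O}$, and the glued function is $u_2^f$. So Theorem 2 applies.

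Restrict the resulting gauge equivalence to $M_1$, and undo the normal form using $k_1=k_2$. This proves Theorem 1 with $\{\varpi>0\}$ in place of $\Gamma$.

The equivalence does not change as $\{\varpi>0\}$ increases. Indeed, an isometry fixing a boundary patch is the identity, and a multiplication operator commuting with $P_1$ is constant. Exhausting $\Gamma$ completes the proof. ∎

*Proof of Corollary 3.* In both cases $P_j1=0$. Hence $e^{-\omega}-1$ solves the $P_1$-equation with zero Cauchy data on $I\times\Gamma$. Extending it by zero across $\Gamma$ and using (UC) gives $\omega=0$.

(a) The isometries $\Phi_t$ intertwine the Laplacians. So $\Phi$ also intertwines $\partial_t$, which means $\partial_t\Phi_t=0$.

(b) Here $g=(\rho/\sigma)\,dx^2$ and $\mu=\sqrt{\rho\sigma}$. Each $\Phi_t$ is a conformal diffeomorphism of $\bar\Omega$ fixing $\Gamma$. It is therefore the identity, by Liouville's theorem if $n\ge3$ and by boundary uniqueness for holomorphic functions if $n=2$.

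Thus $P_1=P_2$, so $\sigma_1/\rho_1=\sigma_2/\rho_2$ and $\nabla\log\sigma_1=\nabla\log\sigma_2$. On $I\times\Gamma$, the equality $\mu_1=\mu_2$ then gives $\sigma_1=\sigma_2$. Hence $\sigma_1=\sigma_2$ and $\rho_1=\rho_2$ everywhere. ∎
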